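\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\title{On odd Morava $K$-theory of almost all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group with classifying space $BG$. Hopkins, Kuhn, and Ravenel conjectured that the Morava $K$-theory $K(n)^*(BG)$ lies in even degrees. Kriz and Lee gave counterexamples at odd primes, and Hutchinson, Marsh, and Strickland suggested that most groups are counterexamples. We prove this. For every prime $p$, all but a $p^{-\Omega(\ell^2)}$ fraction of the groups of order $p^\ell$ have $K(n)^{\odd}(BG)\neq0$ for every $n\geq3$, and also have odd-degree classes in $MU^*(BG)$. At the prime $2$, the same conclusions hold for almost all finite groups.

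The proof rests on an obstruction to evenness that depends only on the commutator map of $G$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Let $p$ be a prime. For $n\geq1$, let $K(n)$ and $E_n$ be Morava $K$-theory and Morava $E$-theory of height $n$ at $p$. Since $E_n$ is $2$-periodic, the odd part of $E_n^*(BG)$ is determined by the $E_n^0$-module $E_n^1(BG)$. Groups are counted up to isomorphism, and implied constants may depend on $p$.

Our main theorem says that this module is almost never zero.

\begin{theorem}\label{thm:main}
Fix a prime $p$. All but a $p^{-\Omega(\ell^2)}$ fraction of the groups $G$ of order $p^\ell$ have the following property. For every $n\geq3$, the module $E_n^1(BG)$ is non-zero, and it needs at least $|G|^{(n-1)/4}$ generators over $E_n^0$.
\end{theorem}

We deduce Theorem~\ref{thm:main} from a statement about individual groups. Let $G$ be a finite group of exponent dividing $p^2$, and let $Z$ be a central subgroup such that $V=G/Z$ is elementary abelian. Commutators define an alternating bilinear map $\beta(gZ,hZ)=[g,h]$ on $V$. For a subspace $U\leq V$, let
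\[
U^\perp:=\{v\in V\mid \beta(u,v)\text{ is trivial for all }u\in U\}.
\]
A subspace $P$ is \emph{totally isotropic} if $P\leq P^\perp$. We call a non-zero totally isotropic subspace $P$ \emph{$k$-isolated} if $\dim(U^\perp)\leq k$ for every hyperplane $U$ of $P$.

\begin{theorem}\label{thm:criterion}
Let $G$ and $V$ be as above, with $|G|\leq p^\ell$. Let $n\geq2$ and $k\geq1$ be integers, and set $D=2n(k+1)p^{2n}$. Suppose that $K(n)^{\odd}(BG)=0$, or that $n=2$ and $E_2^1(BG)=0$. Then the number of $k$-isolated subspaces of $V$ of dimension at most $n$ is at most
\[
(k+1)\binom{\ell+D}{D}.
\]
\end{theorem}

For fixed $p$, $n$, and $k$, this bound is polynomial in $\ell$, while the number of subspaces can be exponential. Theorem~\ref{thm:main} has the following two applications.

\subsection{Application 1: almost no finite group is good}

Call a finite group $G$ \emph{good} at $p$ if $K(n)^{\odd}(BG)=0$ for all $n$. Hopkins, Kuhn, and Ravenel \cite{HKR00} showed that $\dim K(n)^{\mathrm{even}}(BG)-\dim K(n)^{\odd}(BG)$ is the number of conjugacy classes of commuting $n$-tuples of $p$-elements. For a good group, this count therefore gives the dimension of $K(n)^*(BG)$.

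Many groups are known to be good, including abelian groups, symmetric groups \cite{HKR00}, and all groups of order $32$ \cite{Sch11}. The conjecture that all finite groups are good was disproved by Kriz \cite{Kri97} for $p=3$ and $n=2$. His example was then extended as follows.

\begin{theorem}[{\cite{Kri97,KL00}}]\label{thm:prior}
Let $p$ be odd, and let $S$ be a Sylow $p$-subgroup of $\GL(4,p)$. Then $K(n)^{\odd}(BS)\neq0$ for all $n\geq2$.
\end{theorem}

Hutchinson, Marsh, and Strickland \cite{HMS19} wrote that this work suggests that ``most groups of reasonable complexity are probably not good''. In the usual sense of group enumeration, this is the following question.

\begin{problem}\label{prob:main}
Does the proportion of good groups among the groups of order $p^\ell$ tend to $0$ as $\ell\to\infty$? Do almost all groups of order at most $N$ fail to be good at some prime?
\end{problem}

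Theorem~\ref{thm:prior} does not answer either part. Groups with a direct factor $S$ are not good, but they form a vanishing proportion of the groups of order $p^\ell$. Moreover, Su and Xia \cite{SX26}, and independently Li and Qiao \cite{LQ26}, recently proved that almost all finite groups are $2$-groups. So the second part is a question about $p=2$, which Theorem~\ref{thm:prior} excludes.

Both parts of Problem~\ref{prob:main} have a positive answer.

\begin{theorem}\label{thm:good}
For every prime $p$, all but a $p^{-\Omega(\ell^2)}$ fraction of the groups $G$ of order $p^\ell$ satisfy $K(n)^{\odd}(BG)\neq0$ for every $n\geq3$. At $p=2$, the same holds for all but a $2^{-\Omega((\log N)^2)}$ fraction of the groups of order at most $N$.
\end{theorem}

Every finite group has $K(1)^{\odd}(BG)=0$. The only height that Theorem~\ref{thm:good} leaves undecided is therefore $n=2$, and we do not know the typical behaviour there.

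\subsection{Application 2: complex cobordism of classifying spaces}

Kono and Yagita \cite{KY93} conjectured that the Brown--Peterson cohomology $BP^*(BG)$ lies in even degrees for every compact Lie group $G$; see \cite{Kam22} for a recent discussion. Evenness of the complex cobordism $MU^*(BG)$ is also the hypothesis under which Totaro \cite{Tot99} conjectured a topological description of the Chow ring of $BG$. In view of Kriz's example, Totaro expected this hypothesis to fail for some groups. We show that it fails for almost all finite groups.

\begin{theorem}\label{thm:cobordism}
For every prime $p$, all but a $p^{-\Omega(\ell^2)}$ fraction of the groups $G$ of order $p^\ell$ satisfy $MU^{\odd}(BG)\neq0$ and $BP^{\odd}(BG)\neq0$. At $p=2$, the same holds for all but a $2^{-\Omega((\log N)^2)}$ fraction of the groups of order at most $N$.
\end{theorem}

\paragraph{Organisation of the paper.} Section~\ref{sec:prep} states the results that we use from the literature. Section~\ref{sec:criterion} proves Theorem~\ref{thm:criterion}. Section~\ref{sec:random} applies it to random groups and proves Theorems~\ref{thm:main}, \ref{thm:good}, and~\ref{thm:cobordism}.

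\section{Preliminary}\label{sec:prep}

\paragraph{Notations.} When the height $n\geq2$ is fixed, we write $E=E_n$. The centraliser of an element or tuple $\alpha$ of $G$ is $C_G(\alpha)$, and the Frattini subgroup is $\Phi(G)$. We use the fact that $\F_p^r$ has at most $4p^{j(r-j)}$ subspaces of dimension $j$.

\subsection{Morava \texorpdfstring{$E$}{E}-theory of finite groups}

The spectrum $E$ is a commutative $S$-algebra \cite{GH04}, so we may work with $E$-modules as in \cite{EKMM97}. Its coefficients are even and $2$-periodic. The ring
\[
E^0=\mathbb{W}(\F_{p^n})[[u_1,\dots,u_{n-1}]]
\]
is a complete regular local ring of dimension $n$, with maximal ideal $\fm=(p,u_1,\dots,u_{n-1})$. We use a standard coordinate $z$ on its formal group, for which
\begin{equation}\label{eq:pseries}
[p](z)\equiv u_1z^p \pmod{p,\ z^{p+1}},\qquad [p](z)\equiv z^{p^n}\pmod{\fm}.
\end{equation}

\begin{fact}\label{fact:basic}
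Let $G$ be a finite group.
\begin{enumerate}
\item[(1)] $E^*(BG)$ is finitely generated over $E^*$. If $K(n)^{\odd}(BG)=0$, then $E^1(BG)=0$ and $E^0(BG)$ is free over $E^0$ \textup{(\cite[Section 8]{HS99}, \cite[Section 3]{Str98})}.
\item[(2)] The $E$-module $E^{BG}=F(BG_+,E)$ is equivalent to its dual $F_E(E^{BG},E)$.
\end{enumerate}
\end{fact}

Part (2) is obtained by dualising the norm equivalence $L_{K(n)}(E\wedge BG_+)\simeq E^{BG}$ of \cite{HS96}. The hypotheses of Theorem~\ref{thm:criterion} are used only through the next lemma.

\begin{lemma}\label{lem:free}
Suppose that $K(n)^{\odd}(BG)=0$, or that $n=2$ and $E^1(BG)=0$. Then the quotient of $M=E^0(BG)$ by its $E^0$-torsion is free.
\end{lemma}
\begin{proof}
The first case is Fact~\ref{fact:basic}(1). In the second case, consider the universal coefficient spectral sequence \cite[IV.4.1]{EKMM97}
\[
\mathrm{Ext}^{s,t}_{E^*}(E^*(BG),E^*)\Longrightarrow \pi_*F_E(E^{BG},E).
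\]
It is concentrated in even $t$ and $0\leq s\leq2$, so it has no differentials. By Fact~\ref{fact:basic}(2), its edge map gives a surjection $M\to\Hom_{E^0}(M,E^0)$. Over a regular local ring of dimension $2$, the dual of a finitely generated module is free. The two sides have the same rank, so the kernel is the torsion submodule of $M$.
\end{proof}

To compare different heights, we use the character isomorphism of Barthel and Stapleton.

\begin{theorem}[{\cite{BS16}}]\label{thm:BS}
For $0<t<n$, there is a commutative ring $\bar C$, which is an $E_n^0$-algebra and a faithfully flat $E_t^0$-algebra, with the following property. For every finite $p$-group $G$ and every $i$, there is an isomorphism of $\bar C$-modules
\[
\bar C\otimes_{E_n^0}E_n^i(BG)\cong\prod_{[\alpha]}\bar C\otimes_{E_t^0}E_t^i(BC_G(\alpha)),
\]
where $[\alpha]$ runs over the conjugacy classes of commuting $(n-t)$-tuples in $G$.
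\end{theorem}

\subsection{Torsion points and generalised characters}\label{subsec:characters}

Let $L$ be the splitting field, over the fraction field of $E^0$, of the Weierstrass polynomial of $[p^2](z)$. Let $\cO$ be the integral closure of $E^0$ in $L$. It is a complete local normal domain, finite over $E^0$.

The roots of $[p^2](z)$ lie in the maximal ideal of $\cO$. Under the formal sum $\oplus$, they form a group isomorphic to $A:=(\Z/p^2)^n$. Fix a basis $b_1,\dots,b_n$ of this group. Let $T\subseteq\cO$ be the subgroup of roots of $[p](z)$. It is an $\F_p$-vector space with basis $[p](b_1),\dots,[p](b_n)$. We write $\ominus$ for the formal difference.

\begin{lemma}\label{lem:torsion}
\begin{enumerate}
\item[(1)] For $a,b\in T$, the element $a-b$ is a unit multiple of $a\ominus b$ in $\cO$.
\item[(2)] The product of the non-zero elements of $T$ is a unit multiple of $p$.
\item[(3)] For every height-one prime $\fp$ of $\cO$, the set $T\cap\fp$ is a subgroup of $T$ of order at most $p$.
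\end{enumerate}
\end{lemma}
\begin{proof}
The series $x\ominus y$ is $x-y$ times a series with constant term $1$, which gives (1). By Weierstrass preparation, $[p](z)$ is a unit multiple of $g(z)=\prod_{a\in T}(z-a)$ in $E^0[[z]]$. Comparing coefficients of $z$ gives (2).

By (1), $T\cap\fp$ is a subgroup. If $p\notin\fp$, it is trivial by (2). If $p\in\fp$, then $\fp\cap E^0=(p)$ by going down, so $u_1\notin\fp$. By Equation~\eqref{eq:pseries}, $0$ is then a root of multiplicity exactly $p$ of $g$ modulo $\fp$.
\end{proof}

The ring
\[
E^0(BA)=E^0[[z_1,\dots,z_n]]/([p^2](z_1),\dots,[p^2](z_n))
\]
is free over $E^0$, and $E^1(BA)=0$. Let $\theta:E^0(BA)\to\cO$ send $z_i$ to $b_i$. For $f\in E^0(BG)$ and $\alpha\in\Hom(A,G)$, put $f(\alpha):=\theta(\alpha^*f)$. The function $\alpha\mapsto f(\alpha)$ is the \emph{character} of $f$. We need the following part of the character theorem of Hopkins, Kuhn, and Ravenel.

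\begin{theorem}[{\cite[Theorem C]{HKR00}}]\label{thm:HKR}
Let $G$ be a finite group of exponent dividing $p^2$. Taking characters embeds $L\otimes_{E^0}E^0(BG)$ in the $L$-algebra of functions $\Hom(A,G)\to L$.
\end{theorem}

\subsection{Enumerating groups and bilinear maps}

A $p$-group $G$ is said to be of \emph{Frattini class $2$} if $\Phi(G)$ is central and elementary abelian. Higman \cite{Hig60} constructed at least $p^{\frac2{27}\ell^3-\frac49\ell^2}$ such groups of order $p^\ell$. They are now known to account for almost all groups.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{SX26}; see also \cite{LQ26}}]\label{thm:enum}
For fixed $p$, all but a $p^{-\Omega(\ell^2)}$ fraction of the groups of order $p^\ell$ are of Frattini class $2$. All but a $2^{-\Omega((\log N)^2)}$ fraction of the groups of order at most $N$ have order $2^{\lfloor\log_2N\rfloor}$.
\end{theorem}

For an alternating bilinear map $\beta:V\times V\to W$, let $\Aut(\beta)$ be its stabiliser in $\GL(V)\times\GL(W)$. This group always contains $p-1$ pairs of scalars. The next bound is due to Bl\"aser, Li, Qiao, and Rogovskyy \cite[Theorem 1.1]{BLQR25}. We use the uniform version in \cite[Proposition 3.1]{SX26}.

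\begin{theorem}[{\cite{BLQR25,SX26}}]\label{thm:average}
Let $V=\F_p^d$ and $W=\F_p^e$, with $d/3\leq e\leq d$. For large $d$, the average of $|\Aut(\beta)|$ over all alternating bilinear maps $\beta:V\times V\to W$ is at most $p-1+p^{-\Omega(d^2)}$.
\end{theorem}

\section{Isolated subspaces and evenness}\label{sec:criterion}

The proof of Theorem~\ref{thm:criterion} has two parts. We first show that each $k$-isolated subspace gives an $\cO$-linear combination of characters that is $p^k$ times an indicator function. We then show that, after setting the $u_i$ to zero, characters modulo $p^{k+1}$ are determined by the $D$-skeleton of $BG$. The second part is a dimension count in the spirit of the determinant method of Bombieri and Pila \cite{BP89}.

\subsection{Constructing indicator functions}

\paragraph{The setting.} Let $G$, $Z$, $V$, $n$, and $k$ be as in Theorem~\ref{thm:criterion}, and let $d=\dim(V)$. Let $\Lambda$ be the ring of characters of elements of $E^0(BG)$. By Theorem~\ref{thm:HKR}, $\Lambda$ is $E^0(BG)$ modulo torsion. By Lemma~\ref{lem:free}, it has an $E^0$-basis $f_1,\dots,f_r$. By Theorem~\ref{thm:HKR} again, these functions are linearly independent over $L$.

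The \emph{support} of $\xi\in V\otimes_{\F_p}T$ is the smallest subspace $P\leq V$ with $\xi\in P\otimes T$. If $\xi=\sum_ix_i\otimes a_i$ for a basis $a_1,\dots,a_n$ of $T$, the support is $\langle x_1,\dots,x_n\rangle$. Let $X\subseteq V\otimes T$ be the set of tensors with totally isotropic support.

A homomorphism $\alpha:A\to G$ is the same as a commuting tuple $(g_1,\dots,g_n)$ in $G$. Put
\[
\xi_\alpha:=\sum_{i=1}^n g_iZ\otimes[p](b_i).
\]
The map $\alpha\mapsto\xi_\alpha$ sends $\Hom(A,G)$ onto $X$. Through it, we regard functions on $X$ as functions on $\Hom(A,G)$. For $\xi\in X$, let $\delta_\xi$ be the indicator function of $\xi$.

A linear form $\lambda\in V^*$ defines the one-dimensional representation $g\mapsto\exp(2\pi\sqrt{-1}\,\lambda(gZ)/p)$ of $G$. Let $c_\lambda\in\Lambda$ be the character of its Euler class. The Euler class of a tensor product of line bundles is the formal sum of their Euler classes. Hence $c_\lambda$ is the following function on $X$:
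\begin{equation}\label{eq:euler}
c_\lambda(\xi)=(\lambda\otimes1)(\xi)\in T\subseteq\cO.
\end{equation}

\paragraph{Interpolating at a prime of height one.} At such a prime, at most one direction in $T$ degenerates. So we only have to separate $\xi$ from the points of $X$ that differ from it in that direction.

\begin{proposition}\label{prop:local}
Suppose that the support of $\xi\in X$ is $k$-isolated. Then $p^k\delta_\xi\in\cO_\fp\Lambda$ for every height-one prime $\fp$ of $\cO$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:torsion}(3), there is a subgroup $C\leq T$ of order $p$ containing $T\cap\fp$. Choose a basis $a_1,\dots,a_n$ of $T$ with $C=\langle a_n\rangle$. Write $\xi=\sum_ix_i\otimes a_i$, and let $U=\langle x_1,\dots,x_{n-1}\rangle$. Since $U$ contains a hyperplane of the support of $\xi$, we have $k':=\dim(U^\perp)\leq k$.

Choose a basis $\lambda_1,\dots,\lambda_d$ of $V^*$ whose first $k'$ members restrict to a basis of $(U^\perp)^*$. Put $t_i=c_{\lambda_i}(\xi)$, and define two elements of $\cO\Lambda$ by
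\[
F_1=\prod_{i=1}^{d}\ \prod_{b\in T\setminus(t_i\oplus C)}(c_{\lambda_i}-b),
\qquad
F_2=\prod_{i=1}^{k'}\ \prod_{b\in(t_i\oplus C)\setminus\{t_i\}}(c_{\lambda_i}-b).
\]

We claim that $F_1F_2$ vanishes on $X\setminus\{\xi\}$. Let $\xi'\in X$ be a point where it does not vanish. Since $F_1(\xi')\neq0$, Equation~\eqref{eq:euler} gives $c_{\lambda_i}(\xi')\in t_i\oplus C$ for all $i$. Thus $\xi'=\xi+y\otimes a_n$ for some $y\in V$. The supports of $\xi$ and $\xi'$ are totally isotropic, so both $x_n$ and $x_n+y$ lie in $U^\perp$. Hence $y\in U^\perp$. Since $F_2(\xi')\neq0$, we also have $\lambda_i(y)=0$ for $i\leq k'$. Therefore $y=0$, as claimed.

It remains to evaluate at $\xi$. By Lemma~\ref{lem:torsion}(1), each factor of $F_1(\xi)$ is a unit multiple of an element of $T\setminus C$. So $F_1(\xi)$ is a unit of $\cO_\fp$. In the same way, $F_2(\xi)$ is a unit multiple of $(\prod_{a\in C\setminus\{0\}}a)^{k'}$, which divides $p^k$ by Lemma~\ref{lem:torsion}(2). Thus $p^k\delta_\xi$ is an $\cO_\fp$-multiple of $F_1F_2$.
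\end{proof}

\paragraph{Passing from local to global.} This is the only step that uses the freeness of $\Lambda$.

\begin{proposition}\label{prop:global}
Suppose that the support of $\xi\in X$ is $k$-isolated. Then $p^k\delta_\xi\in\cO\Lambda$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:local}, we can write $p^k\delta_\xi=\sum_i\omega_if_i$ with $\omega_i\in L$. These coefficients are unique, so the same proposition shows that they lie in $\cO_\fp$ for every height-one prime $\fp$. As $\cO$ is a normal Noetherian domain, it is the intersection of these localisations.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

\paragraph{Reducing the coefficients.} Let $J=(p^{k+1},u_1,\dots,u_{n-1})\subseteq E^0$. Then $\fm^{k+1}\subseteq J$, and $E^0/J$ has length $k+1$. Consider the $E$-module
\[
h=E/p^{k+1}\wedge_EE/u_1\wedge_E\cdots\wedge_EE/u_{n-1}.
\]
The generators of $J$ form a regular sequence on $E^*$ and on the free module $E^*(BA)$. Therefore
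\begin{equation}\label{eq:h}
h^*=E^*/J,\qquad h^0(BA)=E^0(BA)/JE^0(BA).
\end{equation}

Let $x$ be one of the listed generators of $J$. Since $\pi_1(E/x)=0$, an $E$-module endomorphism of $E/x$ is determined up to homotopy by its restriction along $E\to E/x$. So multiplication by $x$ is null on $E/x$, and hence on $h$. It follows that $J$ annihilates $h^*(Y)$ for every space $Y$.

\paragraph{Discarding classes of high filtration.} With these coefficients, the cohomology of $BA$ is detected in bounded dimension.

\begin{proposition}\label{prop:lens}
There is a finite complex $Y$ of dimension at most $D$ and a map $Y\to BA$ such that $h^0(BA)\to h^0(Y)$ is injective.
\end{proposition}
\begin{proof}
Write $B=B(\Z/p^2)$, and let $z\in E^0(B)$ be the Euler class of the standard line bundle. By Equation~\eqref{eq:pseries}, $z^{p^{2n}}\in\fm E^0(B)$. Hence $z^j\in JE^0(B)$ for $j=(k+1)p^{2n}$.

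The sphere bundle of $j$ copies of the standard line bundle is homotopy equivalent to the lens space $Y_0=S^{2j-1}/(\Z/p^2)$. For any CW complex $Y'$, we have the Gysin exact sequence
\[
h^{-2j}(B\times Y')\xrightarrow{\ z^j\ }h^0(B\times Y')\longrightarrow h^0(Y_0\times Y').
\]
The first map is zero, because $J$ annihilates these groups. So the second map is injective. We apply this to the $n$ factors of $BA=B^n$ in turn, and take $Y=Y_0^n$. Its dimension is $n(2j-1)\leq D$.
\end{proof}

\begin{proposition}\label{prop:length}
The image of the restriction map
\[
\rho:h^0(BG)\longrightarrow\prod_{\alpha\in\Hom(A,G)}h^0(BA)
\]
is an $E^0$-module of length at most $(k+1)\binom{\ell+D}{D}$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:lens} and cellular approximation, $\rho$ kills every class that vanishes on the $D$-skeleton of $BG$. Consider the quotient of $h^0(BG)$ by these classes. By the Atiyah--Hirzebruch spectral sequence, it has a filtration whose factors are subquotients of $H^i(G;h^{-i})$, one for each $0\leq i\leq D$. By Equation~\eqref{eq:h}, $H^i(G;h^{-i})$ has length at most $(k+1)\dim H^i(G;\F_p)$.

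Apply the Lyndon--Hochschild--Serre spectral sequence along a central series of $G$ with factors of order $p$. It shows that the Poincar\'e series of $H^*(G;\F_p)$ is bounded coefficientwise by $(1-t)^{-\ell}$. Therefore $\sum_{i\leq D}\dim H^i(G;\F_p)\leq\binom{\ell+D}{D}$.
\end{proof}

We now compare Propositions~\ref{prop:global} and~\ref{prop:length}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose a prime $\mathfrak q$ of $\cO$ lying over $(u_1,\dots,u_{n-1})$, and let $R$ be the normalisation of $\cO/\mathfrak q$. Then $R$ is a discrete valuation ring, finite over $\mathbb{W}(\F_{p^n})$. The natural map $\sigma:\cO\to R/p^{k+1}R$ kills $J$, and $\sigma(p^k)\neq0$.

For $f\in E^0(BG)$, consider the function $\alpha\mapsto\sigma(f(\alpha))$. By Equation~\eqref{eq:h}, the $E^0$-linear map sending $f$ to this function factors through the image of $\rho$. Let $Q$ be the $R$-span of all these functions. By Proposition~\ref{prop:length}, $Q$ is generated by at most $(k+1)\binom{\ell+D}{D}$ elements. Since $R$ is a discrete valuation ring, so is every submodule of $Q$.

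Suppose that $V$ has $s$ subspaces that are $k$-isolated and of dimension at most $n$. For each of them, choose $\xi\in X$ with that support. By Proposition~\ref{prop:global}, the $s$ functions $\sigma(p^k)\delta_\xi$ lie in $Q$. They are non-zero, and they are supported on pairwise disjoint subsets of $\Hom(A,G)$. So they span a submodule isomorphic to $(R/pR)^s$, which needs $s$ generators. Hence $s\leq(k+1)\binom{\ell+D}{D}$.
\end{proof}

\begin{remark}
Here is a small illustration. For even $d$, give $G=\F_{p^d}\times\F_{p^d}$ the product $(x,w)(x',w')=(x+x',\,w+w'+x(x')^{p^2})$, and take $Z=0\times\F_{p^d}$. Then $\beta(x,y)=xy^{p^2}-x^{p^2}y$, so $\langle x\rangle^\perp=\F_{p^2}x$ for $x\neq0$. There are thus $(p^d-1)/(p^2-1)$ planes that are $2$-isolated. By Theorem~\ref{thm:criterion}, $E_2^1(BG)\neq0$ once $d$ is large.
\end{remark}

\section{Application to almost all finite groups}\label{sec:random}

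\subsection{Isotropic subspaces of random alternating maps}

Fix $0<\epsilon\leq1/20$, to be chosen later in terms of $p$. Let $V=\F_p^d$ and $W=\F_p^e$, where
\begin{equation}\label{eq:range}
|d-2e|\leq\epsilon e.
\end{equation}
Call an alternating bilinear map $\beta:V\times V\to W$ \emph{typical} if it has the following two properties.
\begin{enumerate}
\item[(a)] Every $2$-dimensional subspace $U\leq V$ satisfies $\dim(U^\perp)\leq3\epsilon e$.
\item[(b)] Every non-zero $x\in V$ lies in at least $p^{e/3}$ totally isotropic subspaces of dimension $3$.
\end{enumerate}
Both properties are invariant under $\GL(V)\times\GL(W)$.

\begin{proposition}\label{prop:typical}
Uniformly in the range \eqref{eq:range}, a uniformly random alternating bilinear map $\beta$ is typical with probability $1-p^{-\Omega(e^2)}$.
\end{proposition}
\begin{proof}
Throughout, $e$ is large.

\emph{Property (a).} Let $j=\lceil2\epsilon e\rceil$, and fix a complement of each plane $U$. If $\dim(U^\perp)\geq j+2$, this complement contains a $j$-dimensional subspace $S$ with $\beta(U,S)=0$. For given $U$ and $S$, this happens with probability $p^{-2je}$. By the union bound, it happens for some $U$ and $S$ with probability at most
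\[
p^{2d}\cdot4p^{j(d-j)}\cdot p^{-2je}\leq4p^{2d-2\epsilon^2e^2}.
\]
Otherwise $\dim(U^\perp)\leq j+1\leq3\epsilon e$ for all planes $U$.

\emph{Property (b).} There are fewer than $p^d$ choices of $x$, so it suffices to treat a fixed $x$. Fix a complement $V_0$ of $\langle x\rangle$, and condition on the linear map $\beta(x,\cdot)$. The restriction of $\beta$ to $V_0\times V_0$ is still uniform. We have
\[
\dim(\langle x\rangle^\perp\cap V_0)\geq d-1-e\geq0.95e-1.
\]
So we can choose independent subspaces $Y$ and $Y'$ of $\langle x\rangle^\perp\cap V_0$, of dimensions $a=\lfloor0.8e\rfloor$ and $b=\lfloor0.1e\rfloor$.

First expose $\beta$ on $Y\times Y$. Suppose that some non-zero $y\in Y$ has $\dim(\langle y\rangle^\perp\cap Y)>b$. Then $y$ is orthogonal to a $b$-dimensional subspace of a fixed complement of $\langle y\rangle$ in $Y$. This has probability at most
\[
p^a\cdot4p^{b(a-b)}\cdot p^{-be}\leq4p^{a-b^2}.
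\]
Condition on an outcome where it does not happen. Then $\dim\beta(Y,y)\geq a-b$ for every non-zero $y\in Y$.

Let $v_1,\dots,v_b$ be a basis of $Y'$. The linear maps $\beta(v_i,\cdot):Y\to W$ are independent and uniform. Let $N_i$ be the number of lines $\langle y\rangle\leq Y$ such that $\beta(v_i,y)\in\beta(Y,y)$. The $N_i$ are independent, with common mean
\[
\mu\geq p^{a-1}\cdot p^{a-b-e}\geq p^{e/2-3}.
\]
The values of a uniform linear map at two linearly independent vectors are independent. So each $N_i$ is a sum of pairwise independent indicators, and has variance at most $\mu$. By Chebyshev's inequality,
\[
\Pr[N_i<\mu/2\text{ for all }i]\leq(4/\mu)^b=p^{-\Omega(e^2)}.
\]

Finally, suppose that $N_i\geq\mu/2\geq p^{e/3}$ for some $i$. For each line $\langle y\rangle$ counted by $N_i$, choose $u\in Y$ with $\beta(v_i-u,y)=0$. Then $\langle x,y,v_i-u\rangle$ is totally isotropic of dimension $3$. It meets $Y$ exactly in $\langle y\rangle$, so distinct lines give distinct subspaces.
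\end{proof}

\subsection{From bilinear maps to groups}

Let $G$ be of Frattini class $2$, and put $V=G/\Phi(G)\cong\F_p^d$ and $W=\Phi(G)\cong\F_p^e$. Call $G$ \emph{typical} if \eqref{eq:range} holds and the commutator map $\beta:V\times V\to W$ is typical. Theorem~\ref{thm:average} lets us carry Proposition~\ref{prop:typical} over to isomorphism classes of groups.

\begin{proposition}\label{prop:groups}
All but a $p^{-\Omega(\ell^2)}$ fraction of the groups of order $p^\ell$ are typical.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:enum}, we need only consider groups of Frattini class $2$. We recall their description from \cite{Hig60}, in the form given in \cite[Proposition 2.4]{SX26}.

Fix $d+e=\ell$. Let $\cP$ be the set of pairs $(\beta,\pi)$ in which $\beta:V\times V\to W$ is alternating bilinear and $\pi:V\to W$ is a power map. This means that $\pi$ is linear if $p$ is odd, and quadratic with polarisation $\beta$ if $p=2$. Each $\beta$ occurs in exactly $p^{de}$ pairs, and $\cP$ is in bijection with $\Hom(\F_p^{d(d+1)/2},W)$. Call a pair \emph{admissible} if the corresponding linear map is surjective. The groups with parameters $(d,e)$ correspond to the orbits of $\Gamma=\GL(V)\times\GL(W)$ on admissible pairs, with $\beta$ as the commutator map.

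First suppose that \eqref{eq:range} fails, and write $d=\tau\ell$. Then $|\tau-2/3|\geq\epsilon/12$. On $[0,1]$, the function $\tau^2(1-\tau)/2$ attains its maximum $2/27$ only at $\tau=2/3$. So the number of groups with these parameters is at most
\[
|\cP|=p^{ed(d+1)/2}\leq p^{(2/27-\Omega(1))\ell^3}.
\]
By Higman's lower bound, all such parameters together contribute a $p^{-\Omega(\ell^3)}$ fraction.

Now suppose that \eqref{eq:range} holds. At least a quarter of the pairs are admissible, so there are at least $|\cP|/(4|\Gamma|)$ groups with parameters $(d,e)$. The stabiliser of $(\beta,\pi)$ is contained in $\Aut(\beta)$. By Burnside's lemma, the number of these groups that are not typical is at most
\[
\frac{|\cP|}{|\Gamma|}\cdot\mathbb{E}_\beta\bigl[\mathbf{1}_{\beta\text{ not typical}}\cdot|\Aut(\beta)|\bigr].
\]
Since $|\Aut(\beta)|\geq p-1$ for every $\beta$, the expectation is at most
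\[
(p-1)\Pr[\beta\text{ not typical}]+\mathbb{E}_\beta\bigl[|\Aut(\beta)|-(p-1)\bigr].
\]
Both terms are $p^{-\Omega(\ell^2)}$, by Proposition~\ref{prop:typical} and Theorem~\ref{thm:average}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We now choose $\epsilon$. Put $\gamma=13p^4\epsilon$, and take $\epsilon\leq1/20$ so small that
\begin{equation}\label{eq:epsilon}
\left(\frac{3(4+\gamma)}{\gamma}\right)^{\gamma}\leq p^{1/4}.
\end{equation}
This is possible because the left side tends to $1$ as $\gamma\to0$.

\begin{proposition}\label{prop:centraliser}
Let $G$ be a typical group of order $p^\ell$, with $\ell$ large. Then $E_2^1(BC_G(g))\neq0$ for every $g\in G\setminus\Phi(G)$.
\end{proposition}
\begin{proof}
Let $x\in V$ be the image of $g$. Put $H=C_G(g)$ and $Z=\langle g\rangle\Phi(G)$. Then $H$ has exponent dividing $p^2$, the subgroup $Z$ is central in $H$, and $H/Z=\langle x\rangle^\perp/\langle x\rangle$. Let $k=\lfloor3\epsilon e\rfloor$.

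Let $P\leq V$ be a totally isotropic subspace of dimension $3$ containing $x$. A hyperplane of $P/\langle x\rangle$ has the form $U/\langle x\rangle$ with $\dim(U)=2$. Its orthogonal space in $H/Z$ is $U^\perp/\langle x\rangle$, which has dimension at most $k$ by (a). So $P/\langle x\rangle$ is a $k$-isolated plane in $H/Z$. By (b), there are at least $p^{e/3}$ such planes.

Suppose that $E_2^1(BH)=0$, and apply Theorem~\ref{thm:criterion} to $H$ with $n=2$. For large $e$, we have $D=4(k+1)p^4\leq\gamma e$ and $\ell\leq4e$. The function $t\mapsto(3(\ell+t)/t)^t$ is increasing for $t>0$. Using \eqref{eq:epsilon}, we get
\[
p^{e/3}\leq(k+1)\binom{\ell+D}{D}\leq(k+1)\left(\frac{3(\ell+D)}{D}\right)^{D}\leq(k+1)\,p^{e/4}.
\]
This is false for large $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:groups}, we may assume that $G$ is typical and $\ell$ is large. Let $n\geq3$. Consider the commuting $(n-2)$-tuples
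\[
\alpha=(g,w_1,\dots,w_{n-3}),\qquad g\in G\setminus\Phi(G),\quad w_i\in\Phi(G).
\]
Each has centraliser $C_G(g)$, so $E_2^1(BC_G(\alpha))\neq0$ by Proposition~\ref{prop:centraliser}. Conjugation fixes the $w_i$ and the coset $g\Phi(G)$. These tuples therefore fall into at least $(p^d-1)p^{(n-3)e}$ conjugacy classes.

Apply Theorem~\ref{thm:BS} with $t=2$ and $i=1$. By faithful flatness, $\bar C$ has a prime lying over the maximal ideal of $E_2^0$. Let $\kappa$ be its residue field. Then
\[
\kappa\otimes_{E_n^0}E_n^1(BG)\cong\prod_{[\alpha]}\kappa\otimes_{E_2^0}E_2^1(BC_G(\alpha)).
\]
By Nakayama's lemma, each of the classes above contributes a non-zero factor. So $E_n^1(BG)$ needs at least $(p^d-1)p^{(n-3)e}$ generators. By \eqref{eq:range}, $e\geq\ell/4$ and $d\geq\ell/2+1$ for large $\ell$. The number of generators is thus at least $|G|^{(n-1)/4}$. None of the lower bounds imposed on $\ell$ depends on $n$.
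\end{proof}

\subsection{Proofs of Theorems~\ref{thm:good} and~\ref{thm:cobordism}}

In both theorems, the statement on groups of order at most $N$ follows from the statement on $2$-groups and Theorem~\ref{thm:enum}. It remains to treat a $p$-group $G$ that satisfies the conclusion of Theorem~\ref{thm:main}.

\paragraph{The case of $K(n)$.} If $K(n)^{\odd}(BG)=0$, then $E_n^1(BG)=0$ by Fact~\ref{fact:basic}(1). Hence $K(n)^{\odd}(BG)\neq0$ for every $n\geq3$. This proves Theorem~\ref{thm:good}. \qed

\paragraph{The case of $MU$ and $BP$.} Choose a model of $BG$ with finite skeleta $Y_s$. Landweber \cite{Lan72} (see \cite[Lemma 2.2]{Tot99}) proved the following. For every $s$, the image of $MU^*(Y_{s'})\to MU^*(Y_s)$ is constant for large $s'$, in all degrees at once.

Both $BP$ and $E_3$ are Landweber exact. On finite complexes, they are therefore obtained from $MU^*$ by extension of scalars. So the towers $BP^*(Y_s)$ and $E_3^*(Y_s)$ have the same stabilisation property. In each of the three theories, the cohomology of $BG$ is thus the inverse limit of the tower, and it surjects onto each stable image.

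Let $B$ be $MU$ or $BP$, and suppose that $B^{\odd}(BG)=0$. Then for every $s$, the map $B^{\odd}(Y_{s'})\to B^{\odd}(Y_s)$ is zero for large $s'$. We have $E_3^*(Y_s)=E_3^*\otimes_{B^*}B^*(Y_s)$, and both coefficient rings are even. So $E_3^1(Y_{s'})\to E_3^1(Y_s)$ is zero as well. It follows that $E_3^1(BG)=0$, contrary to the choice of $G$. This proves Theorem~\ref{thm:cobordism}. \qed

\end{document}
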